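\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\tg}{\mathbf{t}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up for a fourth-order dispersive flow]{Finite-time blow-up of closed curves under a fourth-order dispersive flow on the two-sphere}
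\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A fourth-order dispersive flow of closed curves on the two-sphere describes both a Heisenberg spin chain with biquadratic exchange and the tangent of a vortex filament with a deformable core. The flow is known to be locally solvable. Its conserved energy is subcritical for the scaling, and is coercive when a coupling constant $\kappa$ is negative. We prove that for every sufficiently small $\kappa>0$ there are smooth closed curves whose evolution blows up in finite time, whereas all smooth solutions are global for $\kappa<0$. Global existence therefore fails as soon as the quartic part of the energy changes sign. The singularity is asymptotically self-similar. Its profile is a long coil near a great circle which radiates from its two ends, and it is constructed by matched asymptotics and a degree argument.
\end{abstract}
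\maketitle

\section{Introduction}
\label{section:introduction}

A dispersive equation whose unknown takes values in a curved manifold inherits its nonlinearity from the geometry of the target. One asks first whether smooth data generate a solution for a short time, and then whether this solution lives forever. For the Schr\"odinger flow of closed curves in a compact K\"ahler manifold both answers are affirmative; see \cite{koiso,CSU,WZ}. For its fourth-order analogue the first question has been studied in detail. This paper addresses the second, for the model that comes from physics.

Let $\TT=\RR/2\pi\mathbb{Z}$, and let $\Sp\subset\RR^3$ be the unit sphere with its metric $g$ and its complex structure $J_u=u\wedge$. We consider
\begin{align}
&u_t=a\,J_u\nabla_x^3u_x+\{\lambda+b\,g(u_x,u_x)\}J_u\nabla_xu_x+c\,g(\nabla_xu_x,u_x)J_uu_x,
\label{eq:pde}\\
&u(0,x)=u_0(x),
\label{eq:data}
\end{align}
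for $u=u(t,x)\in\Sp$ and $x\in\TT$. Here $\nabla_x$ is the covariant derivative along $u$, and the real constants satisfy
\begin{equation}
a\ne0,\qquad 3a-2b+c=0.
\label{eq:physical}
\end{equation}
With $\lambda=1$ this is the continuum limit of the Heisenberg chain with biquadratic exchange \cite{LPD}. It is also the equation for the unit tangent of a vortex filament in the model of Fukumoto and Moffatt \cite{fukumoto,FM}, and it is the basic example of the generalized bi-Schr\"odinger flow of Ding and Wang \cite{DW}. Put
\[
\kappa=\frac{b+c}{3a}.
\]
Then $b=(1+\kappa)a$ and $c=(2\kappa-1)a$, and \eqref{eq:pde} reads
\begin{equation}
u_t=u\wedge\left[a\,\p_x^4u+\lambda\,\p_x^2u+a(2+\kappa)\,\p_x(|u_x|^2u_x)\right].
\label{eq:pdes2}
\end{equation}
This is the Hamiltonian flow of the conserved energy
\begin{equation}
E(u)=\int_{\TT}\left\{\frac a2|\nabla_xu_x|^2-\frac{a\kappa}4|u_x|^4-\frac\lambda2|u_x|^2\right\}dx.
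\label{eq:energy}
\end{equation}
The equation is completely integrable for $\kappa=1/2$.

The local theory is difficult because the equation loses derivatives and there is no local smoothing on $\TT$. After the work of Chihara and Onodera on the line \cite{CO} and of Chihara on linear systems on the torus \cite{chihara}, it was settled by Onodera \cite{onodera2,onodera3}. We shall use the following statement, which is contained in \cite[Theorem~1.1]{onodera3}.

\begin{quote}
(L) \ If $k\geqslant6$ and $u_{0x}\in H^k$, then \eqref{eq:pde}--\eqref{eq:data} has a unique solution with $u_x\in C([-T,T];H^k)$, where $T>0$ depends on the data only through $\|u_{0x}\|_{H^4}$.
\end{quote}

\noindent
In particular a smooth solution continues, and remains smooth, as long as $\|u_x\|_{H^4}$ is bounded. Other targets and related systems are treated in \cite{onodera4,onodera6}.

Much less is known for large times. In the integrable case, Guo, Zeng and Su \cite{GZS} used the conservation laws to construct weak solutions, and Segata \cite{segata} proved global well-posedness on $\TT$ for the associated fourth-order Schr\"odinger equation. The conditions for global existence in general are raised as a question in \cite{onodera5}. The usual routes to blow-up are not available here. The virial argument for the biharmonic Schr\"odinger equation \cite{BL} needs radial symmetry in dimension at least two. Moreover, negative energy cannot by itself force blow-up for \eqref{eq:pde}, because closed geodesics are stationary solutions. The self-similar singularities of the classical filament equation \cite{GRV} have infinite energy and do not arise from smooth closed curves.

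The purpose of this paper is to show that singularities do form, and to locate the value of $\kappa$ at which they begin. Let $R_\theta$ be the rotation through the angle $\theta$ about the third axis. Our main result is the following.

\begin{theorem}
\label{theorem:blowup}
There exists $\kappa_0>0$ with the following property. Assume \eqref{eq:physical} and $0<\kappa<\kappa_0$, and let $\lambda\in\RR$. Then there are $u_0\in C^\infty(\TT;\Sp)$ with $\int_\TT u_0\,dx=0$, a time $T\in(0,\infty)$, a number $\omega\in\RR$ and a non-constant $U\in C^\infty(\RR;\Sp)$ such that the solution of \eqref{eq:pde}--\eqref{eq:data} is smooth on $([0,T]\times\TT)\setminus\{(T,0)\}$ and
\[
R_{-\omega\log(T-t)}\,u\big(t,(T-t)^{1/4}y\big)\longrightarrow U(y)
\quad\text{in } C^\infty_{\mathrm{loc}}(\RR)\text{ as }t\uparrow T.
\]
Moreover, $(T-t)^{1/4}\|u_x(t)\|_{L^\infty}$ and $(T-t)^{1/8}\|u_x(t)\|_{L^2}$ tend to positive limits.
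\end{theorem}

The complementary statement is much simpler. We include it to show that the range in Theorem~\ref{theorem:blowup} starts at the right place.

\begin{theorem}
\label{theorem:global}
Assume \eqref{eq:physical} and $\kappa<0$, and let $\lambda\in\RR$. Then for every $u_0\in C^\infty(\TT;\Sp)$ the solution of \eqref{eq:pde}--\eqref{eq:data} is smooth on $\RR\times\TT$.
\end{theorem}

\underline{Notation.} \
The standard basis of $\RR^3$ is $e_1,e_2,e_3$, and numerical subscripts on a vector denote its components. The inner product is $(\cdot,\cdot)$. A prime denotes $d/dy$. We write $f\in\Sigma^d$ if $|f^{(l)}(y)|\leqslant C_l(1+|y|)^{d-l}$ for all $l\geqslant0$, and we put $\Sigma^{d+}=\bigcap_{d'>d}\Sigma^{d'}$. Sobolev norms are those of $\RR^3$-valued functions.

\begin{remark}
Since $u_0$ has mean zero, it is the unit tangent of a closed space curve, whose curvature is $|u_x|$. Theorem~\ref{theorem:blowup} thus gives a smooth closed filament whose curvature and bending energy become infinite in finite time in the Fukumoto--Moffatt model.
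\end{remark}

\begin{remark}
Outside a small neighbourhood of $x=0$, the final curve $u(T,\cdot)$ can be prescribed freely if the condition on the mean is dropped. The profile $U$ does not depend on $\lambda$.
\end{remark}

\begin{remark}
The number $\kappa_0$ is not explicit. We do not decide the cases $\kappa=0$ and $\kappa\geqslant\kappa_0$, and we make no claim about the stability of the blow-up.
\end{remark}

The idea of the proof is as follows. For $a=1$ and $\lambda=0$, a self-similar solution is determined by an ordinary differential equation of real order eight, which contains the rate of contraction $\beta$ as a parameter. The profile must be free of a rapidly oscillating mode at infinity. This is the main constraint.

Suppose that the profile runs along a meridian with speed $q$, and put $z=q^{3/2}$. At leading order $z$ is governed, as a function of the polar angle $\theta$, by
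\[
z_{\theta\theta}+\nu^2z=\frac32(1-\cos\theta)\,z^{-5/3},\qquad \nu^2=\frac{9\kappa}8 .
\]
For $\kappa=0$ the solution which leaves the north pole never returns, and $z\sim v\theta$. For small $\kappa>0$ it describes a long arc. It reaches its maximum at
\[
\theta=\frac{\pi}{2\nu}+\text{const}\cdot\nu^{-1/3}v^{-8/3}+o(\nu^{-1/3}).
\]
We obtain a symmetric profile if this maximum falls on a pole. A small outgoing wave at the end of the coil changes $v$ slightly. Because of the large factor $\nu^{-1/3}$, this is enough to place the maximum on a pole for \emph{every} small $\kappa$. The same wave carries spin away from the coil, and the balance of spin determines $\beta>0$.

The wave also tilts the plane of the coil. Correcting the tilt requires that a certain determinant does not vanish, and we do not compute it. Instead we show that, if it vanishes, then a profile made of two coils can be constructed. Finally, the profile is inserted in a closed curve, the term containing $\lambda$ is absorbed to infinite order, and an exact solution is obtained by solving the equation from the singular time.

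Several ingredients have predecessors. Self-similar profiles were obtained from slowly radiating solitons for slightly supercritical equations in \cite{KL,koch,BMR}; there the starting point is an exact soliton, which is not available here. Radiating embedded solitons, and kinks of related fourth-order pendulum equations, are discussed in \cite{YMK,CK}. The substitution $z=q^{3/2}$ is known for second-order Lagrangians \cite{BV}. Lemma~\ref{lemma:outer} is a slow manifold construction in the spirit of \cite{fenichel}. Solving from the singular time goes back to \cite{merle,BW}. Energies built from time derivatives appear for instance in \cite{PTV}. The proof of Theorem~\ref{theorem:global} is a modified energy argument, as in \cite{segata}, based on an algebraic identity also used in \cite{OT}.

In Section~\ref{section:profile} we construct the profile. Theorems~\ref{theorem:blowup} and \ref{theorem:global} are proved in Sections~\ref{section:blowup} and \ref{section:global}.

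\section{Proof of the existence of a self-similar solution}
\label{section:profile}

If $u$ solves \eqref{eq:pdes2}, then $-u$ solves it with $(a,\lambda)$ replaced by $(-a,-\lambda)$. After a change of the time scale we may therefore assume that $a=1$, and we do so from now on. For a curve $U=U(y)$ put
\[
\EE_\kappa(U)=\nabla^3U'+(1+\kappa)|U'|^2\nabla U'+(2\kappa-1)(\nabla U',U')U'.
\]
In this section we prove the following.

\begin{theorem}
\label{theorem:profile}
There exists $\kappa_0>0$ such that for each $\kappa\in(0,\kappa_0)$ there are $\beta>0$ and a non-constant map $U:\RR\to\Sp$ of class $\Sigma^0$ which satisfies
\begin{equation}
U\wedge\EE_\kappa(U)=e_3\wedge U-\beta yU',
\label{eq:profile}
\end{equation}
$U(-y)=R_\pi U(y)$, and $U_3(y)\geqslant1/2$ for large $|y|$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:profile}]
We proceed in five steps.
\begin{enumerate}
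\item[1.] Conserved quantities and two forms of the equation.
\item[2.] Solutions which are regular at infinity.
\item[3.] Long arcs near a great circle.
\item[4.] Linear response of the exit data.
\item[5.] Matching.
\end{enumerate}

\medskip
{\bf 1. Conserved quantities and two forms of the equation.}

For $0\leqslant\kappa\leqslant1$ and $\beta\geqslant0$ consider
\begin{equation}
U\wedge\EE_\kappa(U)=e_3\wedge U-sU',\qquad s'=\beta.
\label{eq:ode}
\end{equation}
A \emph{state} consists of the values of $U,U',U'',U'''$ and $s$ at a point. The system is invariant under $R_\theta$ and under the reflection $(U(y),s(y))\mapsto(U(-y),-s(-y))$. Define
\begin{align*}
\FF&=U\wedge U'''-U'\wedge U''+(2+\kappa)|U'|^2U\wedge U'+sU,\\
\mu&=U_3+(\nabla^2U',U')-\frac12|\nabla U'|^2+\frac{3\kappa}4|U'|^4.
\end{align*}
We have $(\FF-sU)'=U\wedge\EE_\kappa(U)$ and $(\mu-U_3)'=(\EE_\kappa(U),U')$. Hence, taking also the inner product of \eqref{eq:ode} with $U\wedge U'$, we find
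\begin{equation}
\FF'=e_3\wedge U+\beta U,\qquad \mu'=0.
\label{eq:integrals}
\end{equation}

Where $U'\ne0$, write $U'=q\tg$ with $q>0$ and $|\tg|=1$, and put $\nn=U\wedge\tg$. Let $\sigma$ be the arc length and $k$ the geodesic curvature, so that
\begin{equation}
U_\sigma=\tg,\qquad \tg_\sigma=-U+k\nn,\qquad \nn_\sigma=-k\tg.
\label{eq:frenet}
\end{equation}
A direct computation gives
\begin{align*}
\FF&=(q''-q^3k^2+\kappa q^3)\,\nn-\{qq'k+(q^2k)'\}\,\tg+(s-q^3k)\,U,\\
\mu-U_3&=qq''-\frac12(q')^2-\frac32q^4k^2+\frac{3\kappa}4q^4.
\end{align*}
Put $z=q^{3/2}$ and $\nu=(9\kappa/8)^{1/2}$. Then $(q')^2/2=\frac29qz_\sigma^2$ and $q''=\frac23zz_{\sigma\sigma}+\frac29z_\sigma^2$. It follows that
\begin{equation}
(\FF,\nn)=\frac29(z_\sigma^2+\nu^2z^2)+\frac12k^2z^2+(\mu-U_3)z^{-2/3},
\label{eq:H}
\end{equation}
and
\begin{equation}
\begin{aligned}
&z_{\sigma\sigma}+\nu^2z=f:=\frac94k^2z+\frac32(\mu-U_3)z^{-5/3},
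&&k=\frac{s-(\FF,U)}{z^2},\\
&\FF_\sigma=z^{-2/3}(e_3\wedge U+\beta U),
&&s_\sigma=\beta z^{-2/3}.
\end{aligned}
\label{eq:arc}
\end{equation}
The quantities $(U,\tg,z,z_\sigma,\FF,s)$ determine the state.

Near $e_3$ we use the holomorphic coordinate $\psi=2(U_1+iU_2)/(1+U_3)$. In this coordinate \eqref{eq:ode} becomes
\begin{equation}
\psi''''+\NN_\kappa(\psi,\psi',\psi'',\psi''')=\psi+is\psi'.
\label{eq:psi}
\end{equation}
The function $\NN_\kappa$ is real analytic and vanishes to third order at the origin. Each of its terms contains exactly four derivatives. It commutes with multiplication by $e^{i\theta}$ and with complex conjugation. Up to terms of fourth order,
\begin{equation}
\begin{aligned}
\mu&=1-\tfrac12|\psi|^2+\Re(\psi'''\overline{\psi'})-\tfrac12|\psi''|^2,\\
F_3&=s-\tfrac s2|\psi|^2+\Im(\overline\psi\psi'''-\overline{\psi'}\psi'').
\end{aligned}
\label{eq:quadratic}
\end{equation}

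\medskip
{\bf 2. Solutions which are regular at infinity.}

\begin{lemma}
\label{lemma:outer}
There is $\delta>0$ with the following property. Let $0\leqslant\kappa\leqslant1$, let $s_0$, $I_0$ and $\beta/I_0$ be positive and sufficiently small, and let $w\in\CC$ with $|w|=\delta$. Then \eqref{eq:profile} has a solution of class $\Sigma^0$ on $[s_0/\beta,\infty)$ with $U_3\geqslant1/2$. Its state at $s_0/\beta$ depends continuously on $(s_0,I_0,w,\beta)$. At that point
\[
F_3=s_0-I_0+O(s_0I_0+\beta),
\]
and the Cauchy data of $(2/I_0)^{1/2}\psi$ differ by $O(I_0+s_0+\beta/I_0)$ from those of $e^{iy}+we^{-y}$ at $y=0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:outer}]
All constants below are uniform in $\kappa$. With $s=\beta y$, put
\[
r=(1+s)^{-1/3},\qquad \gamma=\beta r^4,\qquad \xi=\int_{s_0/\beta}^y\frac{dy}r .
\]
Then $r_\xi=-\gamma r/3$ and $\gamma_\xi=-4\gamma^2/3$. The functions $\Psi_l=r^l\psi^{(l)}$ satisfy
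\begin{align*}
\p_\xi\Psi_l&=\Psi_{l+1}-\tfrac l3\gamma\Psi_l\qquad(l=0,1,2),\\
\p_\xi\Psi_3&=r^4\Psi_0+i(1-r^3)\Psi_1-\NN_\kappa(\Psi)-\gamma\Psi_3 .
\end{align*}
For $\gamma=0$ the linear part has the solutions $e^{i\zeta\xi}$, where $\zeta^4+(1-r^3)\zeta-r^4=0$. For every $r\in[0,1]$ this polynomial has four simple roots: $\zeta_0\geqslant0$, $\zeta_1<0$, and $\zeta_{\rm s}=\overline{\zeta_{\rm u}}$ with $\Im\zeta_{\rm s}>0$. At $r=1$ they are $1,-1,i,-i$, and $\zeta_0=0$ at $r=0$. Write $\Psi_l=\sum_j\alpha_j(i\zeta_j)^l$.

We remove the rotation by using the variables
\[
X=(\alpha_1,\alpha_{\rm s},\alpha_{\rm u})/\alpha_0\in\CC^3,\qquad I=r^3(s-F_3).
\]
The quantity $I$ is a rotation invariant analytic function of $(\Psi,r)$, for $0\leqslant r\leqslant1$. Hence $I/|\alpha_0|^2$ is an analytic function of $(X,|\alpha_0|^2,r)$. By \eqref{eq:quadratic} it equals $2\zeta_0^3+(1-r^3)/2>0$ when $X=0$ and $\alpha_0=0$. So $(X,I)$ are coordinates modulo rotation when they are small. By \eqref{eq:integrals}, $I_\xi=\gamma(1-U_3-I)$. The system therefore takes the form
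\begin{equation}
X_\xi=G(X,I,r)+\gamma H(X,I,r),\qquad I_\xi=\gamma Ih(X,I,r),
\label{eq:reduced}
\end{equation}
where $G,H,h$ are smooth near $X=0$, $I=0$, and
\[
G(X,0,r)=\operatorname{diag}\big(i(\zeta_j-\zeta_0)\big)X .
\]

Let $X_*(I,r)=O(I)$ be the zero of $G$, and let $\mathcal A(I,r)=\p_XG(X_*,I,r)$. At $r=0$ the constants solve the system with $\gamma=0$, and for them $I=1-U_3$. Thus $X_*(I,0)=0$ and
\begin{equation}
h(X_*(I,r),I,r)=O(r).
\label{eq:h}
\end{equation}
For $\gamma=0$ the system is reversible under $\psi(\xi)\mapsto\overline{\psi(-\xi)}$. This map preserves $I$, and so it fixes $X_*$. For $I\geqslant0$ the spectrum of the real matrix $\mathcal A$ is therefore symmetric about the origin. In particular its two simple eigenvalues near $\pm i(\zeta_1-\zeta_0)$ are purely imaginary. Consequently there is a smooth matrix $S(I,r)=\mathrm{Id}+O(I)$ such that $S^{-1}\mathcal AS$ is block diagonal with three real $2\times2$ blocks. The first block is skew-symmetric. The symmetric parts of the second and the third are at most $-2c$ and at least $2c$ respectively, for some $c>0$.

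Since $\mathcal A$ is invertible, for each $M$ we can solve successively for the coefficients of a polynomial
\[
X_M(I,r,\gamma)=X_*+\gamma X^{(1)}(I,r)+\dots+\gamma^{M-1}X^{(M-1)}(I,r)
\]
such that the graph $X=X_M$ is invariant under \eqref{eq:reduced} up to an error $O(\gamma^M)$. Let $\bar I$ solve $\bar I_\xi=\gamma\bar Ih(X_M(\bar I,r,\gamma),\bar I,r)$ with $\bar I(0)=I_0$. By \eqref{eq:h} and $\int_0^\infty\gamma(r+\gamma)\,d\xi\leqslant3+\beta$, the function $\bar I$ stays comparable to $I_0$. Put
\[
W=S(\bar I,r)^{-1}\big(X-X_M(I,r,\gamma)\big),\qquad D=I-\bar I,\qquad Z=(W,D).
\]
Then $Z_\xi=\mathcal D(\xi)Z+\mathcal R(\xi,Z)$, where $\mathcal D$ consists of the three blocks above, evaluated at $(\bar I,r)$, and of a zero block for $D$. If $\beta$ is small depending on $M$, then
\[
|\mathcal R|\leqslant C_0(|Z|^2+\gamma|Z|)+C_M\gamma^M,\qquad |\p_Z\mathcal R|\leqslant C_0(|Z|+\gamma),
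\]
with $C_0$ independent of $M$.

We integrate the second component of $W$ forward from the value $w$ at $\xi=0$. We integrate the other components of $Z$ backward from the value $0$ at infinity. Put $\Omega(\xi)=\delta e^{-c\xi}+\gamma^{M-2}$. Since $\int_\xi^\infty\gamma^{M-1}d\xi=\frac{3}{4(M-2)}\gamma^{M-2}$, we have
\[
\int_\xi^\infty(\Omega+\gamma)\Omega\,d\xi'
+\int_0^\xi e^{-2c(\xi-\xi')}(\Omega+\gamma)\Omega\,d\xi'
\leqslant C\Big(\delta+\beta+\frac1M\Big)\Omega(\xi).
\]
The term $C_M\gamma^M$ contributes $O(C_M\beta)\Omega$. Fix $M$ large and $\delta$ small, and let $\beta$ be small. Then the integral equation is a contraction on the set $\{|Z|\leqslant2\Omega\}$. Its solution depends continuously on the parameters, by uniqueness and dominated convergence.

The last component of $\mathcal R$ is $O(\gamma|Z|)$, so $D=O(\beta)$. In particular $I(0)>0$, and then $I>0$ for all $\xi$ by \eqref{eq:reduced}. Since $G$ is linear in $X$ when $I=0$, the term $|Z|^2$ in the bound for $\mathcal R$ carries the factor $O(I_0)$ or $O(D/|Z|)$. Hence
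\[
X(0)=(0,w,0)+O(I_0+\beta),\qquad I(0)=I_0+O(\beta).
\]
We recover $\psi$ by integrating the equation for the argument of $\alpha_0$, starting from $\alpha_0(0)>0$. The quadratic part of $I$ is conserved by the linear flow with $\gamma=0$, and so it is independent of $\alpha_{\rm s}$ when $\alpha_{\rm u}=0$. Thus $I(0)=2\alpha_0(0)^2\{1+O(I_0+s_0+\beta)\}$. This proves the assertions about the state at $s_0/\beta$. Also $|\psi|^2\leqslant CI_0$ everywhere.

It remains to show that $\psi\in\Sigma^0$; now $\beta$ is fixed. Let $M'>M$, and put $W'=S(I,r)^{-1}(X-X_{M'})$. Then $W'=O(\gamma^{M-2})$. For large $\xi$ it satisfies a linear equation whose principal part is block diagonal as above, with a perturbation of norm at most $2C_0\gamma$ and a source $O(\gamma^{M'})$. On a half-line $\xi\geqslant\xi_1$ the corresponding integral equation is a contraction for both weights $\gamma^{M-2}$ and $\gamma^{M'-1}$. Hence $W'=O(\gamma^{M'-1})$. By differentiating the equation, the same bound holds for all derivatives of $W'$.

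The equilibrium $X_*$ represents a solution $\alpha e^{i\zeta\xi}$ of the system with $\gamma=0$, where $\zeta=\zeta(I,r)$ is smooth, vanishes at $r=0$, and satisfies $(1+O(I))\zeta^4+(1-r^3)\zeta=r^4$. Therefore $\zeta=O(r^4)$, and
\[
\psi'/\psi=r^{-1}\Psi_1/\Psi_0=r^3\phi(I,r)+O(\gamma^{M'-2}),
\]
with $\phi$ smooth. The error term may be differentiated. The operator $\gamma^{-1}\p_\xi=\beta^{-1}(1+\beta y)\p_y$ acts on functions of $(I,r)$ as $Ih\,\p_I-\frac r3\p_r$. Since $M'$ is arbitrary, we conclude that $\psi'/\psi\in\Sigma^{-1}$. As $\psi$ is bounded, $\psi\in\Sigma^0$.
\end{proof}

\medskip
{\bf 3. Long arcs near a great circle.}

Let $\kappa=\beta=s=0$. The curve $(\sin\theta,0,\cos\theta)$ solves \eqref{eq:ode} if $\theta''''=\sin\theta$. Let $\Gamma$ be the solution with $\theta=e^y+O(e^{3y})$ as $y\to-\infty$. Along $\Gamma$ we have $\mu=1$, $k=0$, $\nn=e_2$ and $\FF=F_2e_2$, and we may take $\sigma=\theta$. Thus
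\[
z_{\sigma\sigma}=\tfrac32(1-\cos\sigma)z^{-5/3}\geqslant0,
\]
and $z,z_\sigma>0$ for small $\sigma>0$. Hence $z$ is convex and grows at least linearly. The right-hand side is then integrable, so $z_\sigma$ increases to a finite limit $v_0>0$. By \eqref{eq:H}, $\FF$ is bounded.

Fix a large negative number $y_*$. For a unit vector $\nn\ne\pm e_3$, let $f_1(\nn)$ be the normalized projection of $e_3$ on $\nn^\perp$, and let $f_2(\nn)=\nn\wedge f_1(\nn)$. Put
\[
B=(\nn\wedge\FF)_3,\qquad c_0=\int_0^{\pi/2}(\sin\chi)^{-2/3}\,d\chi .
\]

\begin{lemma}
\label{lemma:arc}
There is a neighbourhood $\mathcal O$ of the state of $\Gamma$ at $y_*$ with the following properties.

{\rm(i)} Let $\kappa=\beta=0$. For an initial state in $\mathcal O$, the limits $v,\nn^\infty,\FF^\infty$ of $z_\sigma,\nn,\FF$ as $\sigma\to\infty$ exist. These \emph{exit data} are $C^1$ functions on $\mathcal O$, and $F_3^\infty=F_3$.

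{\rm(ii)} At the state of $\Gamma$, the subspace $\{ds=d\mu=dF_3=0\}$ has dimension six, and the differential of $(v,n_3^\infty,B^\infty)$ maps it onto $\RR^3$.

{\rm(iii)} Let $\kappa>0$ be small and $0\leqslant\beta\leqslant\nu^{1/3}$. After $y$ has increased by some $Y$, the solution with initial state in $\mathcal O$ reaches a state where $z_\sigma=0$ and $z$ is comparable to $1/\nu$. We call this state the \emph{summit}. At the summit,
\[
U=\cos\Theta\,f_1(\nn)+\sin\Theta\,f_2(\nn),
\]
where $\Theta\in\RR$. The summit, $Y$ and $\Theta$ are continuous in the initial state and in $\beta$. As $\kappa\to0$, the values at the summit satisfy, uniformly,
\begin{gather*}
\nn\to\nn^\infty,\qquad \FF\to\FF^\infty,\qquad (\FF,\nn)\to\frac29v^2,\\
\nu^{1/3}Y\to c_0v^{-2/3},\qquad
\nu^{1/3}\Big(\Theta-\frac\pi{2\nu}\Big)\to\frac32c_0\,\mu\,v^{-8/3}.
\end{gather*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:arc}]
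Let $z_1$ be large. If $\mathcal O$ and $\kappa$ are small, the solution crosses $z=z_1$ transversally, near the corresponding state of $\Gamma$. We measure $\sigma$ from this crossing. Define $\varrho$ and $\chi$ by
\[
\nu z=\varrho\sin\chi,\qquad z_\sigma=\varrho\cos\chi;
\]
for $\nu=0$ this means $\varrho=z_\sigma$ and $\chi=0$. Define $g_1,g_2$ and $\widetilde\FF$ by
\begin{gather*}
U=\cos\sigma\,g_1+\sin\sigma\,g_2,\qquad \tg=-\sin\sigma\,g_1+\cos\sigma\,g_2,\\
\widetilde\FF=\FF+z^{-2/3}(e_3\wedge\tg+\beta\tg).
\end{gather*}
By \eqref{eq:frenet} and \eqref{eq:arc},
\begin{gather*}
\varrho_\sigma=f\cos\chi,\qquad \chi_\sigma=\nu\,(1-zf/\varrho^2),\qquad |\p_\sigma(g_1,g_2,\nn)|\leqslant C|k|,\\
\widetilde\FF_\sigma=(e_3\wedge\,\cdot+\beta)\Big(kz^{-2/3}\nn-\tfrac23z^{-5/3}z_\sigma\tg\Big).
\end{gather*}

Suppose that $\chi\leqslant\pi/2$, $v_0/2\leqslant\varrho\leqslant2v_0$ and $|\FF|+|s|\leqslant K$. Then $k=O(z^{-2})$ and $f=O(z^{-5/3})$. If $z_1$ is large, it follows that $\nu/2\leqslant\chi_\sigma\leqslant2\nu$, and hence that $z\geqslant c(z_1+\sigma)$ and $\nu\sigma\leqslant\pi$. Consequently
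\begin{equation}
|\p_\sigma(\varrho,g_1,g_2,\nn,\widetilde\FF)|\leqslant C_K(z_1+\sigma)^{-5/3}.
\label{eq:tail}
\end{equation}
The variation of $s$ is at most $C\beta\nu^{-1/3}\leqslant C$, with $C$ independent of $K$, and it vanishes if $\beta=0$. We fix $K$ large and then $z_1$ large. The assumed bounds then persist until $\chi=\pi/2$, and for all $\sigma$ if $\nu=\beta=0$.

Let $\nu=\beta=0$. Regard $\mu$ and $s$ as parameters, and substitute $z=z_1+\int_0^\sigma\varrho$. The derivatives of the right-hand sides with respect to $(\varrho,g_1,g_2,\nn,\widetilde\FF,\mu,s)$, and $(z_1+\sigma)$ times their derivatives with respect to $z$, obey the bound \eqref{eq:tail}. So the integral form of the system is a contraction in the space of bounded continuous functions, with constant $O(z_1^{-2/3})$. The implicit function theorem gives (i). It also shows that the exit data differ from the values of $(z_\sigma,\nn,\FF)$ at $z=z_1$ by $O(z_1^{-2/3})$ in the $C^1$ norm.

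To prove (ii) we may work on the section $z=z_1$, with $z_1$ as large as we wish. At $\Gamma$, \eqref{eq:H} gives
\[
dF_2=\tfrac49z_\sigma\,dz_\sigma+z_1^{-2/3}(d\mu-dU_3),
\]
and $dB=F_2\,dn_1-dF_1$. Thus $ds,d\mu,dF_3$ are independent. On their common kernel, $z_\sigma$, $n_3$ and $B$ can be varied independently by means of bounded variations of the variables. The last sentence of the preceding paragraph now gives (ii).

For (iii), define the summit by $\chi=\pi/2$. This is a transversal crossing, so it depends continuously on the data. The limits of $\nn$, $\FF$ and $\varrho$ follow from \eqref{eq:tail} and from continuous dependence on bounded intervals. The limit of $(\FF,\nn)$ then follows from \eqref{eq:H}. By dominated convergence,
\[
\nu^{1/3}\int z^{-2/3}d\sigma=\int(\varrho\sin\chi)^{-2/3}\frac{\nu}{\chi_\sigma}\,d\chi\longrightarrow c_0v^{-2/3},
\]
which is the assertion about $Y$.

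Next we integrate the equation for $\chi$. Since $\chi(0)=O(\nu)$, the summit is attained at
\[
\sigma=\frac\pi{2\nu}+\int\frac{zf}{\varrho^2}\,d\sigma+O(1)
=\frac\pi{2\nu}+\frac32\int\frac{\mu-U_3}{\varrho^2z^{2/3}}\,d\sigma+O(1).
\]
The contribution of $U_3$ is $O(1)$, as we see by inserting $U=-\tg_\sigma+k\nn$ and integrating by parts. The contribution of $\mu$ is $\nu^{-1/3}(\frac32c_0\mu v^{-8/3}+o(1))$. Finally, by \eqref{eq:tail} the frame $(g_1,g_2,\nn)$ stays near a fixed frame whose third vector is $e_2$. Hence $g_1=\cos\vartheta f_1(\nn)+\sin\vartheta f_2(\nn)$ for a bounded continuous angle $\vartheta$, and we take $\Theta=\sigma+\vartheta$.
\end{proof}

\medskip
{\bf 4. Linear response of the exit data.}

Let $\WW$ be the real vector space spanned by $\cos y$ and $\sin y$.

\begin{lemma}
\label{lemma:response}
There are a non-zero linear form $\ell$ on $\WW$ and an isomorphism $\PP=(\PP_1,\PP_2):\WW\to\RR^2$ with the following property. Let $\kappa=\beta=0$ and $s=O(\ep^2)$. Let $\psi$ be the solution of \eqref{eq:psi} which has the same Cauchy data at $y=0$ as
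\[
\ep\{h_+e^y+h_-e^{-y}+p(y)\},
\]
where $(h_+,h_-,p)$ ranges over a compact subset of $(0,\infty)\times\CC\times(\WW+i\WW)$. Put $\Lambda=-\log(\ep h_+)$. Then for small $\ep>0$ the state at $\Lambda+y_*$ belongs to $\mathcal O$, and uniformly as $\ep\to0$,
\begin{align*}
v&=v_0+\ep\,\ell\big(\Re p(\cdot+\Lambda)\big)+o(\ep),\\
(n_3^\infty,B^\infty)&=\ep\,\PP\big(\Im p(\cdot+\Lambda)\big)+o(\ep).
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:response}]
In the coordinate $\psi$ we have $\Gamma=e^y+O(e^{3y})$. The linearization of \eqref{eq:psi} at $\Gamma$, with $s=0$, differs from $d''''=d$ by terms with coefficients $O(e^{2y})$. Its solutions which are bounded as $y\to-\infty$ therefore form a real space of dimension six. Each of them is asymptotic to an element $p$ of $\WW+i\WW$, and every such $p$ occurs. The solutions asymptotic to $0$ are spanned by $\Gamma'$ and $i\Gamma$.

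The differentials of the first integrals $\mu$ and $F_3$ vanish on bounded solutions, by \eqref{eq:quadratic} and the decay of $\Gamma$. So the bounded solutions fill the subspace in Lemma~\ref{lemma:arc}(ii). The functions $v,n_3^\infty,B^\infty$ are invariant under translation and rotation, so their differentials vanish on $\Gamma'$ and $i\Gamma$. They thus define a linear map of $\WW+i\WW$ onto $\RR^3$. Conjugation of $\psi$ is a symmetry when $s=0$. It preserves $v$ and changes the signs of $n_3^\infty$ and $B^\infty$. Hence this linear map has the form $p\mapsto(\ell(\Re p),\PP(\Im p))$. Since it is onto, $\ell\ne0$ and $\PP$ is an isomorphism.

Now put $d(y)=\psi(y+\Lambda)-\Gamma(y)$ for $-\Lambda\leqslant y\leqslant y_*$. At $y=-\Lambda$ the Cauchy data of $d$ are those of
\[
d_0(y)=\ep\{h_-e^{-y-\Lambda}+p(y+\Lambda)\}
\]
up to $O(\ep^3)$. As long as $d,d',d'',d'''$ are bounded by $K\ep$, we have
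\[
|d''''-d|\leqslant CK\ep e^{2y}+C_K(\ep^2e^y+\ep^3).
\]
We apply the variation of constants formula and use $e^\Lambda=O(1/\ep)$. It shows that $d-d_0$ and its first three derivatives are bounded by $CK\ep e^{2y}+C_K\ep^2\Lambda$. The assumed bound therefore persists up to $y_*$, if $K$ and $|y_*|$ are large and $\ep$ is small.

Take any sequence $\ep\to0$ along which $p(\cdot+\Lambda)$ converges. By the estimate just proved, a subsequence of $d/\ep$ converges locally in $C^3$ to a bounded solution of the linearized equation, asymptotic to $\lim p(\cdot+\Lambda)$. The lemma follows because the exit data are $C^1$.
\end{proof}

\medskip
{\bf 5. Matching.}

Let $(A,\hat s,\hat\beta)$ range over a compact subset of $(\CC\setminus\{0\})\times(0,\infty)^2$. We apply Lemma~\ref{lemma:outer} with
\[
I_0=2\ep^2|A|^2,\quad s_0=\ep^2\hat s,\quad \beta=\ep^2\nu^{1/3}\hat\beta,\quad
\overline w=\delta\frac A{|A|}\,(\ep\delta|A|)^{-i},
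\]
and reflect the solution by $y\mapsto-y$. We obtain a solution $U^-$ of \eqref{eq:profile} on $(-\infty,-s_0/\beta]$, and we continue it to the right. In this step $o(1)$ denotes a quantity which tends to zero, uniformly in the parameters, when first $\kappa\to0$ and then $\ep\to0$.

After a rotation, the Cauchy data of $U^-$ at $-s_0/\beta$ have the form required in Lemma~\ref{lemma:response}. By the choice of $w$ they satisfy $h_+=\delta|A|+o(1)$ and $p(y+\Lambda)=Ae^{-iy}+o(1)$. For fixed $\ep$ the number $\Lambda$ is bounded, so on this part of the orbit we may pass to the limit $\kappa,\beta\to0$ by continuous dependence. Put
\[
\ell^-=\ell(\Re Ae^{-iy}),\qquad \PP^-=\PP(\Im Ae^{-iy}).
\]
By \eqref{eq:quadratic} and Lemmas~\ref{lemma:outer}--\ref{lemma:response}, the solution $U^-$ has a summit at a point $y^-$, and there
\begin{equation}
\begin{aligned}
&\mu=1-2\ep^2|A|^2+o(\ep^2),&&F_3=\ep^2(2|A|^2-\hat s)+o(\ep^2),\\
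&(\FF,\nn)=\tfrac29v_0^2+\tfrac49v_0\ep\,\ell^-+o(\ep),&&(n_3,B)=\ep\,\PP^-+o(\ep),\\
&\nu^{1/3}\big(\Theta-\tfrac\pi{2\nu}\big)=c_1-c_2\ep\,\ell^-+o(\ep),&&\nu^{1/3}y^-=c_3-\hat s/\hat\beta+o(1).
\end{aligned}
\label{eq:summit}
\end{equation}
Here $c_1=\frac32c_0v_0^{-8/3}$, $c_2=4c_0v_0^{-11/3}$ and $c_3=c_0v_0^{-2/3}$. For fixed $\ep$ and $\kappa$, the left-hand sides are continuous in the parameters.

It suffices to choose the parameters so that $U^-$ extends to $y=0$ and
\begin{equation}
U^-(0)=\pm e_3,\qquad \nabla(U^-)'(0)=0.
\label{eq:centre}
\end{equation}
Indeed, $U^-(y)$ and $R_\pi U^-(-y)$ then have the same state at $y=0$, and together they form the required profile.

We shall use the following consequence of Brouwer's degree. If a $C^1$ map between open subsets of $\RR^n$ has a non-degenerate zero, then every continuous map which is uniformly close to it near that zero also has a zero.

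Choose $\Lambda_1$ so that $p_1=\sin(y+\Lambda_1)$ spans the kernel of $\ell$, and put $p_2=\cos(y+\Lambda_1)$. Then $\ell(p_2)\ne0$, and
\begin{equation}
\ell^-=0\quad\Longleftrightarrow\quad Ae^{-iy}\in\RR\,(p_1+ip_2).
\label{eq:kernel}
\end{equation}

\smallskip
\emph{Case 1: $\PP_1(p_2)\ne0$.} Choose an integer $m$ such that $\pi m$ lies within $\pi$ of $\pi/(2\nu)+\nu^{-1/3}(c_1-c_2\ep)$. By \eqref{eq:summit}, the map
\[
(A,\hat s,\hat\beta)\longmapsto\big(\ep^{-1}\nu^{1/3}(\Theta-\pi m),\ \ep^{-1}n_3,\ \ep^{-2}F_3,\ \nu^{1/3}y^-\big)
\]
differs by $o(1)$ from
\[
\big(c_2(1-\ell^-),\ \PP_1^-,\ 2|A|^2-\hat s,\ c_3-\hat s/\hat\beta\big).
\]
By \eqref{eq:kernel}, the real linear map $A\mapsto(\ell^-,\PP_1^-)$ is invertible. So the limiting map has a non-degenerate zero, at which $A\ne0$, $\hat s>0$ and $\hat\beta>0$.

Fix a small $\ep$. For every sufficiently small $\kappa$ we then find parameters for which $y^-=0$, and $n_3=0$, $\Theta=\pi m$, $F_3=0$ at the summit. There $U=\pm e_3$ and $s=0$, so $k=0$ by \eqref{eq:arc}. Since also $z_\sigma=0$, we obtain \eqref{eq:centre}.

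\smallskip
\emph{Case 2: $\PP_1(p_2)=0$.} Then $\PP_1(p_1)\ne0$ and $\PP_2(p_2)\ne0$, because $\PP$ is an isomorphism. We restrict $\ep$ by the condition $\log(1/\ep)\in\Lambda_1+2\pi\mathbb Z$, and we introduce two more parameters $\alpha,\vartheta$ near $0$. Let $U^+$ be the solution of \eqref{eq:profile} whose Cauchy data at $y=0$ are those of
\[
\ep\{2e^{-\alpha}\sinh y+\rho\,e^{i\vartheta}\sin y\}.
\]
It satisfies \eqref{eq:centre}, and $F_3(0)=0$. By \eqref{eq:quadratic}, its first integral is $\mu=1+\ep^2(4e^{-2\alpha}-\rho^2)+O(\ep^4)$. We determine $\rho$, continuously in the parameters, by requiring that $U^+$ and $U^-$ have the same value of $\mu$. Then
\[
\rho=\rho_0+o(1),\qquad \rho_0=(4e^{-2\alpha}+2|A|^2)^{1/2}.
\]
Put
\[
\ell^+=\rho_0\cos\vartheta\sin\alpha\,\ell(p_2),\qquad
\PP^+=\rho_0\sin\vartheta\,\PP(\cos\alpha\,p_1+\sin\alpha\,p_2).
\]
By Lemmas~\ref{lemma:arc} and \ref{lemma:response}, $U^+$ has a summit at a point $y^+>0$. The formulas \eqref{eq:summit} hold there with $\ell^+,\PP^+$ in place of $\ell^-,\PP^-$, except that now $F_3=o(\ep^2)$ and $\nu^{1/3}y^+=c_3+o(1)$.

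We mark the values at the two summits by $\pm$. We claim that it is enough to solve
\begin{equation}
\begin{gathered}
(\FF,\nn)^-=(\FF,\nn)^+,\qquad \Theta^-+\Theta^+\in2\pi\mathbb Z,\qquad n_3^-=-n_3^+,\\
B^-=B^+,\qquad F_3^-=-F_3^+,\qquad y^-=-y^+ .
\end{gathered}
\label{eq:match}
\end{equation}
The condition on $n_3$ gives a rotation $R=R_\theta$ with $\nn^-=-R\nn^+$. The conditions on $F_3$, $(\FF,\nn)$ and $B$ then give $\FF^-=-R\FF^+$. Since $f_1(-R\nn)=Rf_1(\nn)$ and $f_2(-R\nn)=-Rf_2(\nn)$, the condition on $\Theta$ gives $U^-=RU^+$ and $\tg^-=-R\tg^+$ at the summits. Also $s^-=-s^+$, and $z_\sigma=0$ at both.

Thus $z^-$ and $z^+$ solve the same equation \eqref{eq:H}, in which $k^2z^2=(s-(\FF,U))^2z^{-2}$. Its right-hand side is strictly increasing in $z$ when $z$ is comparable to $1/\nu$. So $z^-=z^+$. It follows that $U^-(y)$ and $RU^+(-y)$ have the same state at $y^-$. They therefore coincide, and $U^-$ satisfies \eqref{eq:centre}. This proves the claim.

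Let $\eta>0$. Choose an integer $m$ such that $2\pi m$ lies within $2\pi$ of $\pi/\nu+\nu^{-1/3}(2c_1-c_2\ep\eta)$, and impose $\Theta^-+\Theta^+=2\pi m$. After the same normalization as in Case~1, the six equations \eqref{eq:match} differ by $o(1)$ from
\begin{gather}
\ell^--\ell^+=0,\quad \ell^-+\ell^+=\eta,\quad \PP_1^-+\PP_1^+=0,\quad \PP_2^--\PP_2^+=0,
\label{eq:limit}\\
\hat s=2|A|^2,\qquad \hat s/\hat\beta=2c_3.
\label{eq:limit2}
\end{gather}
The left-hand sides of \eqref{eq:limit} are smooth functions of $(A,\alpha,\vartheta)$ and vanish at the origin. Their differential there is invertible. Indeed, on its kernel the first two equations give $\alpha=0$ and $\ell^-=0$. So $Ae^{-iy}=\tau(p_1+ip_2)$ with $\tau\in\RR$, by \eqref{eq:kernel}. The third equation becomes $2\vartheta\PP_1(p_1)=0$, so $\vartheta=0$. The fourth becomes $\tau\PP_2(p_2)=0$, so $A=0$.

Hence for a fixed small $\eta>0$ the system \eqref{eq:limit} has a non-degenerate solution. Since $\ell^-=\eta/2$, it has $A\ne0$. Then \eqref{eq:limit2} determines $\hat s>0$ and $\hat\beta>0$ non-degenerately. We fix a small admissible $\ep$, and conclude that \eqref{eq:match} has a solution for every sufficiently small $\kappa>0$.

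In both cases the profile is non-constant, and by Lemma~\ref{lemma:outer} it has the stated behaviour at infinity. Theorem~\ref{theorem:profile} is proved.
\end{proof}

\section{Proof of Theorem~\ref{theorem:blowup}}
\label{section:blowup}

Equation \eqref{eq:pdes2} is invariant under $u(t,x)\mapsto-u(T-t,x)$. It is therefore enough to construct a solution for small $t>0$ which is singular at $(t,x)=(0,0)$.

\begin{proof}[Proof of Theorem~\ref{theorem:blowup}]
Take the profile of Theorem~\ref{theorem:profile}, replace it by $U((4\beta)^{-1/4}y)$, and put $\omega=1/(4\beta)$. Then
\[
u^0(t,x)=R_{\omega\log t}\,U(x/t^{1/4})
\]
solves \eqref{eq:pdes2} with $\lambda=0$ on $(0,\infty)\times\RR$. We denote the right-hand side of \eqref{eq:pdes2} by $\VV_1[u]$, and we call $u_t-\VV_1[u]$ the \emph{error} of a map $u$. The proof has four steps.
\begin{enumerate}
\item[1.] An energy estimate for the linearized equation.
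\item[2.] The linearized profile equation.
\item[3.] An approximate solution on the circle.
\item[4.] Passage to an exact solution.
\end{enumerate}

\medskip
{\bf 1. An energy estimate for the linearized equation.}

Let $H_u$ be the covariant linearization of $\EE_\kappa(u)+\lambda\nabla_xu_x$. It is the Hessian of \eqref{eq:energy}, and so it is symmetric in $L^2$. It equals $\nabla_x^4$ plus an operator of order two, whose coefficients involve at most three derivatives of $u$. The linearization of \eqref{eq:pdes2} is $\nabla_tV=J_uH_uV$.

\begin{lemma}
\label{lemma:energy}
Let $x$ range over $\RR$ or over a circle of length at least $2\pi$, and let $|\lambda|\leqslant1$. Suppose that $\p_x^ju$ and $\p_x^ju_t$ are bounded by $K_0$ for $j\leqslant4$ and $1\leqslant t\leqslant2$. If $V$ is a tangent field along $u$ with $\nabla_tV=J_uH_uV+f$, then for $t,t'\in[1,2]$,
\[
\|V(t)\|_{H^2}\leqslant K\Big(\|V(t')\|_{H^2}+\Big|\int_{t'}^t\|f\|_{H^2}\,d\tau\Big|\Big),
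\]
where $K$ depends only on $K_0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:energy}]
For large $K_1$, the quantity $\int\{(H_uV,V)+K_1|V|^2\}\,dx$ is comparable to $\|V\|_{H^2}^2$. Since $(H_uV,J_uH_uV)=0$, its time derivative is
\[
\int\big\{([\nabla_t,H_u]V,V)+2(H_uV,f)+2K_1(J_uH_uV+f,V)\big\}\,dx .
\]
The operator $[\nabla_t,H_u]$ has order at most three. After integration by parts, this expression is bounded by $C\|V\|_{H^2}(\|V\|_{H^2}+\|f\|_{H^2})$. Gronwall's inequality completes the proof.
\end{proof}

\medskip
{\bf 2. The linearized profile equation.}

Let $\lambda=0$, and write a field along $u^0$ as $R_{\omega\log t}V(t,y)$, where $y=x/t^{1/4}$. The linearized equation becomes $(t\p_t-\LL)V=0$, where $\LL$ is an ordinary differential operator of order four along $U$. For large $y$, in the coordinate $\psi$,
\begin{equation}
(m-\LL)V=\Big(m+i\omega-\frac14y\p_y\Big)V-iV''''-\sum_{l=0}^3\big(a_lV^{(l)}+b_l\overline V^{(l)}\big),
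\label{eq:L}
\end{equation}
with $a_l,b_l\in\Sigma^{l-4}$. We call a field \emph{symmetric} if $V(-y)=R_\pi V(y)$. For a solution of $(m-\LL)V=F$ with $F$ symmetric, this property is equivalent to
\begin{equation}
V(0)=\nabla^2V(0)=0.
\label{eq:bc}
\end{equation}

\begin{lemma}
\label{lemma:corrector}
Let $m_0>0$, let $n\geqslant0$ be an integer, and let $F\in\Sigma^{(4m_0-4)+}$ be a symmetric field along $U$. Then the equation
\[
(t\p_t-\LL)(t^{m_0}V)=t^{m_0}(\log t)^nF
\]
has a solution $V$ which is a polynomial in $\log t$ with symmetric coefficients in $\Sigma^{4m_0+}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:corrector}]
We first study $(m-\LL)V=F$ for large $y$. Non-real values of $m$ are treated by complexifying the real vector space of fields.

The operator $m+i\omega-\frac14y\p_y$ annihilates $y^{4m+4i\omega}$. On $\Sigma^d$ with $d<4\Re m$ it has a right inverse, given by integration from infinity, which preserves the order and is holomorphic in $m$. The remaining part of \eqref{eq:L} lowers the order by four. By iteration we obtain, up to errors of arbitrarily negative order, two approximate solutions of the homogeneous equation with leading terms $y^{4m+4i\omega}$ and $iy^{4m+4i\omega}$. For $m$ near $m_0$ we obtain in the same way an approximate solution of the inhomogeneous equation.

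To remove the errors, put $\xi=\frac34y^{4/3}$ and $\Psi=(y^{-l/3}V^{(l)})_{0\leqslant l\leqslant3}$. The equation becomes
\[
\Psi_\xi=\{\mathcal A_0+O(1/\xi)\}\Psi+(\text{source}).
\]
The eigenvalues of $\mathcal A_0$ are $i\zeta$ with $\zeta^4+\zeta/4=0$. They are simple. Two are purely imaginary, one has negative real part, and one has positive real part. We integrate the stable component forward from a large $\xi_0$ and the other components backward from infinity. For large $N$ and $\xi_0$ this gives a contraction in the norm $\sup\xi^N|\Psi|$, uniformly for $m$ in a bounded set. The solution is holomorphic in $m$.

The homogeneous solutions in this class are parametrized by their stable component at $\xi_0$, so they form a space of real dimension two. They decay exponentially, because the contraction also works with an exponential weight. It follows that the exact solutions obtained from longer iterations differ from the first ones by exponentially decaying terms. Hence the exact solutions are symbols of the same order as their leading terms.

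Extend all these solutions to $[0,\infty)$. On any bounded interval of values of $m$ we now have four independent homogeneous solutions in $\Sigma^{4m}$, analytic in $m$. Let $D(m)$ be the determinant of the four real conditions \eqref{eq:bc} on these solutions.

Suppose that $D(m)=0$ for some $m<-1$. Then there is a non-zero symmetric $V\in\Sigma^{4m}\subset H^\infty(\RR)$ such that $t^mR_{\omega\log t}V(x/t^{1/4})$ solves the linearized equation along $u^0$. Lemma~\ref{lemma:energy}, applied backward from $t=2$ to $t=1$, gives $1\leqslant K'2^m$ with $K'$ independent of $m$. This is false for large negative $m$. Thus $D$ does not vanish identically.

We conclude that $(m-\LL)V(m)=F$ has a symmetric solution $V(m)$ which is meromorphic near $m_0$. On small circles about $m_0$ it is bounded in $\Sigma^d$, for any given $d>4m_0$. The function
\[
t^{m_0}V=\Re\frac{n!}{2\pi i}\oint\frac{t^mV(m)}{(m-m_0)^{n+1}}\,dm
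\]
has the required properties.
\end{proof}

\medskip
{\bf 3. An approximate solution on the circle.}

Now let $\lambda$ be arbitrary. We construct a map $u^{\rm a}:(0,t_0]\times\TT\to\Sp$, smooth up to $t=0$ for $x\ne0$, with the following properties. Put $\varrho=(t+x^4)^{1/4}$ for $|x|\leqslant\pi$.
\begin{enumerate}
\item[(A1)] $|\p_t^j\p_x^lu^{\rm a}|\leqslant C_{j,l}\,\varrho^{-4j-l}$ for all $j,l$.
\item[(A2)] $|\p_x^l(u^{\rm a}-u^0)|\leqslant C_l\,\varrho^{1-l}$ for all $l$.
\item[(A3)] The error of $u^{\rm a}$ and all its derivatives are $O(t^N)$ for every $N$.
\item[(A4)] $\int_\TT u^{\rm a}(0,x)\,dx=0$.
\end{enumerate}
Let $\mathcal S^d$ be the class of functions which are smooth for $t\geqslant0$, $0<\varrho\ll1$, and satisfy $|\p_t^j\p_x^lf|\leqslant C_{j,l}\,\varrho^{d-4j-l}$.

Choose a smooth map $(p,V)\mapsto\operatorname{Exp}_pV\in\Sp$, defined for small $V\in T_p\Sp$, with $\operatorname{Exp}_pV=p+V+O(|V|^2)$. We require that it commutes with $R_\theta$, and that it is addition in the coordinate $\psi$ when $p_3\geqslant0$. Such a map is obtained by patching with a cut-off function of $p_3$ and normalizing. Substitute the formal series
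\[
u=R_{\omega\log t}\operatorname{Exp}_{U(y)}\Big(\sum_{j\geqslant1}t^{j/2}V_j(\log t,y)\Big)
\]
in \eqref{eq:pdes2}. In the variable $y$, the term containing $\lambda$ carries the factor $t^{1/2}$. We obtain
\[
(t\p_t-\LL)(t^{j/2}V_j)=t^{j/2}F_j,
\]
where $F_j$ is determined by $V_1,\dots,V_{j-1}$.

Suppose that each $V_{j'}$ with $j'<j$ is a polynomial in $\log t$ with symmetric coefficients in $\Sigma^{2j'+}$. For large $y$ the time derivative is linear in the $V_{j'}$, so $F_j$ comes only from the spatial part of the equation. By counting derivatives, its coefficients are symmetric and lie in $\Sigma^{(2j-4)+}$. Lemma~\ref{lemma:corrector} then provides $V_j$ with the same properties.

Put $w_j=R_{\omega\log t}\,t^{j/2}V_j$. We claim that $u^0\in\mathcal S^0$ and that $w_j\in\mathcal S^d$ for every $d<2j$. This is clear in a region $|x|\leqslant Kt^{1/4}$. For $|x|\geqslant Kt^{1/4}$, with $K$ large, we use the coordinate $\psi$. There $|\p_x^lu^0|\leqslant C|x|^{-l}$, and the time derivatives of $u^0$ are estimated by means of its equation. For every $\ep>0$ we also have
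\[
|\p_x^lw_j|\leqslant C|x|^{2j-l}t^{-\ep}.
\]
The equation for $w_j$ expresses $\p_tw_j$ through $x$-derivatives of $u^0,w_1,\dots,w_j$. It gives $|\p_x^l\p_tw_j|\leqslant C|x|^{2j-4-l}t^{-\ep}$ for every $\ep>0$. Integrating in time from $(x/K)^4$, we get $|\p_x^lw_j|\leqslant C|x|^{2j-l-4\ep}$. The equation then yields the bounds for the time derivatives, and the claim follows.

Let $\chi$ be a cut-off function equal to $1$ near $0$. If $\delta_j\to0$ fast enough, the sum $w=\sum_j\chi(\varrho^4/\delta_j)w_j$ satisfies $w-\sum_{j\leqslant M}w_j\in\mathcal S^{2M+1}$ for every $M$. By Taylor's formula, the error of $\operatorname{Exp}_{u^0}w$ belongs to $\mathcal S^{2M-3}$ for every $M$. That is, the error is smooth and vanishes to infinite order at $(0,0)$.

Restrict $\operatorname{Exp}_{u^0}w$ to a small interval $|x|\leqslant x_0$, and extend it smoothly to a map $u^1:[0,t_0]\times\TT\to\Sp$, singular only at $(0,0)$. Since $x_0$ is small, we can arrange that $u^1(0,\cdot)$ has mean zero.

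For $x\ne0$, equation \eqref{eq:pdes2} has a unique formal power series solution in $t$ with constant term $u^1(0,x)$, and this series has length one. Compare its coefficients with the Taylor coefficients of $u^1$ at $t=0$. By induction, their differences extend to smooth functions on $\TT$ which vanish to infinite order at $x=0$. Indeed, each difference is a sum of products which contain a derivative of the error of $u^1$, and whose other factors grow at most like a power of $1/|x|$.

By Borel's lemma there is a smooth $\RR^3$-valued function $\phi$ on $[0,t_0]\times\TT$ which has these differences as its Taylor coefficients at $t=0$. It vanishes to infinite order at $(0,0)$. Put
\[
u^{\rm a}=\frac{u^1+\phi}{|u^1+\phi|},
\]
after decreasing $t_0$ if necessary. The error of $u^{\rm a}$ is smooth on $[0,t_0]\times\TT$, and its Taylor series at $t=0$ vanishes. This is (A3). The other three properties are clear from the construction.

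\medskip
{\bf 4. Passage to an exact solution.}

For a solution $u$ put $\VV_k=\nabla_t^{k-1}u_t$. Using the equation, we regard $\VV_k=\VV_k[u]$ as a differential expression in $x$ of order $4k$. Its leading part is $J_u^kP_u\p_x^{4k}u$, where $P_u$ is the orthogonal projection on $T_u\Sp$. We have
\begin{equation}
\nabla_t\VV_k[u]=J_uH_u\VV_k[u]+\mathcal R_k[u],
\label{eq:Vk}
\end{equation}
where $\mathcal R_1=0$ and $\mathcal R_{k+1}=\nabla_t\mathcal R_k+J_u[\nabla_t,H_u]\VV_k$. The operator $[\nabla_t,H_u]$ has order at most three, and its coefficients have order at most seven. By induction, $\mathcal R_k[u]$ has order at most $4k-1$.

Fix $k\geqslant2$ and put $m=4k+2$. For small $T$, rescale the interval $[T,2T]$ to $[1,2]$ by replacing $(t,x)$ with $(Tt,T^{1/4}x)$. Then $\lambda$ is replaced by $\lambda T^{1/2}$, and $\TT$ by a longer circle. By (A1), all derivatives of the rescaled $u^{\rm a}$ are bounded uniformly in $T$. By (A3), its error is $O(T^N)$ in every Sobolev norm.

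Let $u$ be a smooth solution and put $Z=u-u^{\rm a}$. We claim that, in the rescaled variables and as long as $\|Z\|_{H^m}\leqslant1$,
\begin{equation}
\|Z(t)\|_{H^m}\leqslant K_m\|Z(1)\|_{H^m}+C_{m,N}T^N\qquad(1\leqslant t\leqslant2),
\label{eq:difference}
\end{equation}
where $K_m$ is independent of $T$ and $N$. To prove this, put
\[
W=\VV_k[u]-P_u\VV_k[u^{\rm a}].
\]
Since $u_t=\VV_1[u]$, the expression $(\nabla_t-J_uH_u)(P_u\VV_k[u^{\rm a}])$ depends on $u$ through at most four $x$-derivatives. When $u$ is replaced by $u^{\rm a}$, it becomes $\mathcal R_k[u^{\rm a}]+O(T^N)$. So \eqref{eq:Vk} and the algebra property of $H^1$ give
\[
\|\nabla_tW-J_uH_uW\|_{H^2}\leqslant C\|Z\|_{H^m}+C_NT^N .
\]
Next, $W-J_u^kP_u\p_x^{4k}Z$ is bounded in $H^2$ by $C\|Z\|_{H^{m-1}}$. Differentiating $|u|^2=|u^{\rm a}|^2=1$, we see that the normal part of $\p_x^mZ$ obeys the same bound in $L^2$. By interpolation, $\|Z\|_{H^m}$ is therefore comparable to $\|W\|_{H^2}+\|Z\|_{L^2}$. Finally, $\|Z_t\|_{L^2}\leqslant C\|Z\|_{H^4}+C_NT^N$. Since $m\geqslant10$, Lemma~\ref{lemma:energy} applies to $W$, and Gronwall's inequality gives \eqref{eq:difference}.

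Let $u_n$ be the solution given by (L) with $u_n=u^{\rm a}$ at $t=2^{-n}$. For dyadic $T\geqslant2^{-n}$, let $d_n(T)$ be the supremum of the rescaled $H^m$ norm of $u_n-u^{\rm a}$ over $[T,2T]$. The rescaled norms on consecutive intervals are equivalent, with a fixed constant. By \eqref{eq:difference},
\[
d_n(2^{-n})\leqslant C_{m,N}2^{-nN},\qquad d_n(2T)\leqslant K_m'd_n(T)+C'_{m,N}T^N,
\]
as long as these quantities are at most $1$. If $2^N>2K_m'$, induction gives $d_n(T)\leqslant C''_{m,N}T^N$ for $2^{-n}\leqslant T\leqslant T_m$, where $T_m>0$ and $C''_{m,N}$ are independent of $n$. By (L), these bounds also guarantee that $u_n$ exists up to the time $T_{10}$.

By the Arzel\`a--Ascoli theorem, a subsequence of $u_n$ converges to a solution $u$ on $(0,T_{10}]\times\TT$. For all $m$ and $N$ we have $\|u(t)-u^{\rm a}(t)\|_{H^m}=O(t^N)$ as $t\downarrow0$. In particular, for each $m$, $u(t)\in H^m$ when $t$ is small. By (L) it follows that $u$ is smooth on the whole of $(0,T_{10}]\times\TT$.

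The map $u$ inherits from $u^{\rm a}$ its smoothness up to $t=0$ for $x\ne0$. By (A2),
\[
R_{-\omega\log t}\,u(t,t^{1/4}y)\to U(y)\quad\text{in }C^\infty_{\rm loc}(\RR).
\]
By (A1), $t^{1/4}|u_x(t,t^{1/4}y)|\leqslant C(1+|y|)^{-1}$. Hence
\[
t^{1/4}\|u_x(t)\|_{L^\infty}\to\|U'\|_{L^\infty},\qquad t^{1/8}\|u_x(t)\|_{L^2}\to\|U'\|_{L^2}.
\]
The right-hand side of \eqref{eq:pdes2} is an $x$-derivative, so $\int_\TT u\,dx$ is constant in time. It vanishes by (A4). With $T=T_{10}$, the solution $-u(T-t,x)$ has all the properties stated in the theorem, with profile $-U$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:global}}
\label{section:global}

\begin{proof}[Proof of Theorem~\ref{theorem:global}]
Since $\kappa<0$ and $\|u_x\|_{L^2}\leqslant C\|u_x\|_{L^4}$, the conservation of \eqref{eq:energy} bounds $\|u_x\|_{L^2}+\|\nabla_xu_x\|_{L^2}$ uniformly in time. By (L), it remains to bound $\|u_x\|_{H^4}$ on bounded time intervals.

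We use the Hasimoto transformation. Lift $u$ to $x\in\RR$, choose a unit field $\mathbf e$ with $\nabla_x\mathbf e=0$, and identify $J_u$ with $i$. Write $u_x=Q\mathbf e$, $u_t=p\,\mathbf e$ and $\nabla_t\mathbf e=iA\mathbf e$. Then
\[
p=i\{Q_{xxx}+(\lambda+b|Q|^2)Q_x+c\Re(Q_x\overline Q)Q\},
\]
and $Q_t+iAQ=p_x$, $A_x=-\Im(p\overline Q)$. The last expression is an $x$-derivative. After multiplying $\mathbf e$ by a phase depending on $t$, we have
\[
A=-\Re(Q_{xx}\overline Q)+\frac12|Q_x|^2-\frac\lambda2|Q|^2-\frac{3\kappa}4|Q|^4 .
\]
This function is periodic, so the holonomy of $\mathbf e$ is independent of $t$. Hence $Q=\sum Q_k(t)e^{ikx}$, where $k$ runs over a fixed coset of $\mathbb Z$, and
\[
\p_tQ_k=i(k^4-\lambda k^2)Q_k
+i\!\!\sum_{k_1-k_2+k_3=k}\!\!m(k_1,k_2,k_3)\,Q_{k_1}\overline{Q_{k_2}}Q_{k_3}
+\frac{3i\kappa}4(|Q|^4Q)_k .
\]
Here $m$ is a real polynomial of degree at most two. We know that $\|Q\|_{H^1}$ is bounded, and we must bound $\|Q\|_{H^4}$.

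Let $\sum_*$ denote the sum over $k_1-k_2+k_3-k_4=0$, and put $\Pi=Q_{k_1}\overline{Q_{k_2}}Q_{k_3}\overline{Q_{k_4}}$. The cubic term contributes $i\sum_*M\Pi$ to the time derivative of $\sum(1+k^8)|Q_k|^2$. Here $M$ is a real polynomial of degree at most ten. We may take it symmetric in $(k_1,k_3)$ and in $(k_2,k_4)$, and antisymmetric under the exchange of these two pairs. It then vanishes when $k_1=k_2$ and when $k_1=k_4$. Hence
\[
M=(k_1-k_2)(k_1-k_4)P,\qquad \deg P\leqslant8 .
\]
On the set of summation we have the identities
\begin{align*}
k_1^2-k_2^2+k_3^2-k_4^2&=2(k_1-k_2)(k_1-k_4),\\
k_1^4-k_2^4+k_3^4-k_4^4&=(k_1-k_2)(k_1-k_4)\Phi,
\end{align*}
where $\Phi=\sum_jk_j^2+2(k_1+k_3)^2$. Define
\[
\mathcal H=\sum(1+k^8)|Q_k|^2-\Re\sum\nolimits_*\frac{P}{1+\Phi}\,\Pi .
\]
The quartic part of $d\mathcal H/dt$ has the multiplier $i(1+2\lambda)M/(1+\Phi)$. This multiplier, and those of the parts of degree six and eight, are bounded by $C(1+K)^8$, where $K$ is the largest of the frequencies involved in absolute value. The two largest frequencies are comparable, and $\sum|Q_k|\leqslant C\|Q\|_{H^1}$. Therefore
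\[
\Big|\frac{d\mathcal H}{dt}\Big|\leqslant C\|Q\|_{H^4}^2 .
\]
In the same way, the second term of $\mathcal H$ is bounded by $C\|Q\|_{H^3}^2$. By interpolation, $\mathcal H+C_1$ is comparable to $1+\|Q\|_{H^4}^2$ for a large constant $C_1$. Gronwall's inequality gives the required bound.
\end{proof}

\end{document}
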